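\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{enumerate}
\usepackage[pdfborder={0 0 0}]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{Step}{Step}
\numberwithin{equation}{section}

\newcommand{\ch}{\mathrm{ch}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Tan}{\mathrm{Tan}}
\newcommand{\Sec}{\mathrm{Sec}}
\newcommand{\Sing}{\mathrm{Sing}}
\def\cI{\mathcal{I}}
\def\cJ{\mathcal{J}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\km{\mathfrak{m}}
\def\C{\mathbb C}
\def\P{\mathbb P}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}

\begin{document}

\title[The Barth--Ionescu conjecture]{Complete intersections and the Barth--Ionescu conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

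\begin{abstract}
We prove the Barth--Ionescu conjecture: apart from the Grassmannian $\Gr(2,5)$, every smooth complex projective variety whose degree is smaller than its dimension is a complete intersection.

We deduce it from the following criterion, valid in all dimensions and codimensions. A smooth subvariety of $\P^N$ with canonical bundle $\cO(-r)$ is a complete intersection if $2r>N+1$. The Grassmannian $\Gr(2,5)$ and the spinor tenfold show that equality cannot be allowed.
\end{abstract}
\maketitle

\section{Introduction}

This article is concerned with numerical conditions that force a complex projective variety to be a complete intersection. Throughout, $X\subset\P^N$ is a variety of dimension~$n$, codimension $c=N-n$ and degree $d$.

\subsection{Varieties of small degree}

Hartshorne \cite{Hartshorne} conjectured that $X$ is a complete intersection if it is smooth and $n>2c$. The conclusion is known to hold for smooth varieties whose degree is small enough. A theorem of Barth and Van de Ven (see \cite{BarthICM,BV}) gives it when $n$ exceeds a quadratic function of $d$. For $c=2$, Ran \cite{Ran} showed that $d\leq n$ suffices, and his bound was improved in \cite{BC,HS}. In arbitrary codimension, Bertram, Ein and Lazarsfeld \cite{BEL} obtained the sufficient condition $2cd\leq N$. As the codimension of a nondegenerate variety may be as large as $d-1$, this condition is again quadratic in $d$ in general.

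The expected answer is linear. It is the content of the Barth--Ionescu conjecture (see \cite{IR} and \cite[Chapter 5]{Russo}), which we prove.

\begin{thm}[Theorem \ref{BI}]
\label{BIintro}
Let $X\subset\P^N$ be a smooth variety with $d\leq n-1$. Then either $X$ is a complete intersection, or $X$ is the Grassmannian $\Gr(2,5)$ in its Pl\"ucker embedding in a linear subspace $\P^9\subset\P^N$.
\end{thm}

The hypothesis is optimal in every dimension $n\geq3$, since the Segre variety $\P^1\times\P^{n-1}\subset\P^{2n-1}$ has degree $n$. If the codimension is taken into account, one may allow much larger degrees, up to about $n^2/8$ when $c$ is close to $n/2$.

\begin{thm}[Theorem \ref{degree}]
\label{degreeintro}
A smooth nondegenerate variety $X\subset\P^N$ such that
$$d\leq c\Big\lfloor\frac{n-c}{2}\Big\rfloor+1$$
is a complete intersection.
\end{thm}

For $\Gr(2,5)\subset\P^9$ and for the spinor tenfold $S_{10}\subset\P^{15}$, which are not complete intersections, the right-hand side equals $4$ and $11$, and the degrees are $5$ and $12$.

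\subsection{Fano varieties of large index}

The classification results of Ionescu \cite{Ionescu} reduce the Barth--Ionescu conjecture to a problem about Fano varieties. The Fano case of Hartshorne's conjecture was singled out by Ionescu and Russo \cite{IR}, who proved the conjecture for varieties cut out by quadrics. In codimension $2$, the Fano case is due to Ballico and Chiantini \cite{BC}. We derive Theorems \ref{BIintro} and \ref{degreeintro} from the next statement, in which nothing is assumed about the equations of $X$.

\begin{thm}[Theorem \ref{index}]
\label{indexintro}
Let $X\subset\P^N$ be a smooth variety such that $\omega_X\simeq\cO_X(-r)$. If $2r>N+1$, then $X$ is a complete intersection.
\end{thm}

Both $\Gr(2,5)$ and $S_{10}$ satisfy $2r=N+1$. We do not classify the varieties on this boundary, and we do not prove Hartshorne's conjecture for all Fano varieties.

Theorem \ref{indexintro} contains the criterion of \cite{BEL}, by which a smooth variety cut out scheme-theoretically by forms of degree $\delta\leq N/2c$ is a complete intersection. Indeed, the conormal bundle twisted by $\cO_X(\delta)$ is then globally generated, so that $r\geq N+1-c\delta$. In \S\ref{parfurther}, we give two other applications: a criterion in terms of Castelnuovo--Mumford regularity, and a criterion for singular varieties.

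\subsection{Strategy of the proof}

We first show that the normal bundle $\cN$ of $X$ has the Chern classes of a sum of line bundles $\cO_X(a_i)$. As in \cite{IR}, we consider the variety $L\subset\P^{n-1}$ of lines of $X$ through a general point. A formula of the kind used by Araujo and Castravet \cite{AC} relates $\cN$ to the normal bundle $Q$ of $L$. Barth's theorem implies that the Chern classes of $Q$ below the top one are multiples of powers of the hyperplane class, and the self-intersection formula takes care of the top one. The pull-back of $c(\cN)$ to the family of lines is thus the expansion of a rational function of one variable. Its terms of degree $>c$ vanish. When $2r>N+1$, the family is large enough for this to force the rational function to be a polynomial, and the integrality of the $a_i$ follows.

We then construct the equations of $X$ one at a time. The Riemann--Roch theorem provides a new equation of the expected degree, and we must check that it is transverse to the previous ones along $X$. For this, we adapt Ran's idea \cite{Ran} of using top Chern classes of twists of the normal bundle to produce multisecant lines through a given point. We work in arbitrary codimension, with lines that have high contact with $X$ at a single point and that lie in the hypersurfaces already constructed.

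\subsection{Conventions}
\label{conventions}

A variety is an integral projective scheme over $\C$, and we assume that $n\geq1$. We say that $X$ is a complete intersection if its homogeneous ideal $I_X$ is generated by $c$ forms. Chern classes live in singular cohomology with rational coefficients, which we extend to $\C$ when needed. The letter $h$ denotes the hyperplane class of $\P^N$ and its pull-backs.

If $X$ is smooth, we let $\cN$ be its normal bundle. By the Euler sequence, $\cN(-1)$ is a quotient of $\cO_X^{N+1}$. If $\omega_X\simeq\cO_X(-r)$, we set $s:=n+1-r$. Then
\begin{equation}
\label{c1}
c_1(\cN)=(c+s)h,
\end{equation}
and the inequality $2r>N+1$ is equivalent to $n\geq c+2s$.

We will use the following classical results on a smooth variety $X\subset\P^N$.
\begin{enumerate}[(A)]
\item (Barth \cite{Barth}, Larsen \cite{Larsen}.) One has $H^{2k}(X,\Q)=\Q h^k$ if $2k\leq n-c$. If $n\geq c+2$, then $\Pic(X)$ is generated by $\cO_X(1)$.
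\item (Fulton--Hansen \cite{FH}, see also \cite[\S3.4]{Lazarsfeld}.) Let $\Tan(X)$ be the union of the embedded tangent spaces of $X$. If $\dim\Tan(X)<2n$, then $\Tan(X)$ equals the secant variety $\Sec(X)$.
\item (Kobayashi--Ochiai \cite{KO}.) If $\omega_X\simeq\cO_X(-r)$, then $s\geq0$. If $s=0$, then $X$ is linear. If $s=1$, then $X$ is a quadric hypersurface in its span.
\end{enumerate}

\section{Lines and Chern classes of the normal bundle}
\label{seclines}

In this section, we compute the Chern classes of the normal bundle of a variety of large index. We introduce the family of lines in \S\ref{parlines}, study its normal bundle in \S\ref{parQ}, and prove the integrality of the Chern roots of $\cN$ in \S\ref{parroots}.

We fix a smooth variety $X\subset\P^N$ with $\omega_X\simeq\cO_X(-r)$, such that $c\geq1$, $s\geq1$ and $n\geq c+2s$. The last inequality will be used in the two equivalent forms
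\begin{equation}
\label{ranges}
2s\leq n-c\qquad\textrm{and}\qquad c+s\leq r-1.
\end{equation}

\subsection{Lines through a general point}
\label{parlines}

By Mori's theorem, every point of the Fano variety $X$ lies on a rational curve of anticanonical degree $\leq n+1$ (see \cite[V.1.6]{Kollar}). This curve is a line because $2r>n+1$. Fix a general point $x\in X$. Every line of $X$ through $x$ has a globally generated normal bundle in $X$ (see \cite[II.3.11]{Kollar}), of degree $r-2$. The scheme parametrizing these lines is therefore smooth of pure dimension $r-2$. Let $L$ be one of its connected components.

The lines of $\P^N$ through $x$ form a projective space $\P^{N-1}$, and those that are tangent to $X$ at $x$ form a linear subspace $\P^{n-1}$ containing $L$. Let $\lambda\in H^2(L,\Q)$ be the hyperplane class. Denote by $M$ and $Q$ the normal bundles of $L$ in $\P^{N-1}$ and in~$\P^{n-1}$. Then $Q$ has rank $s$, and
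\begin{equation}
\label{MQ}
\ch(M)=c\,e^{\lambda}+\ch(Q).
\end{equation}

Let $C\subset L\times X$ be the universal line, with projections $\pi:C\to L$ and $\mu:C\to X$, and set $\cO_C(1):=\mu^*\cO_X(1)$. The $\P^1$-bundle $\pi$ has two disjoint sections: the section $L_0:=L\times\{x\}$, and the inverse image $L_\infty$ of a hyperplane not containing $x$. As this hyperplane is identified with the space of lines through $x$, the class $h$ restricts to $\lambda$ on $L_\infty\simeq L$. Since $h=[L_\infty]$ in $H^2(C,\Q)$, we get
\begin{equation}
\label{hlambda}
h^{k+1}=h\cdot\pi^*\lambda^k\qquad\textrm{and}\qquad\pi_*h^{k+1}=\lambda^k\qquad\textrm{for }k\geq0.
\end{equation}
In particular, $h^k$ is non-zero on $C$ for $0\leq k\leq r-1=\dim C$.

\begin{lem}
\label{chN}
The following identity holds in $H^*(C,\Q)$:
$$\mu^*\ch(\cN)=c+(1-e^{-h})\cdot\pi^*\ch(M).$$
\end{lem}

\begin{proof}
Twist the exact sequence of normal bundles
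$$0\to\cN_{C/L\times X}\to\cN_{C/L\times\P^N}\to\mu^*\cN\to0$$
by $\cO_C(-L_0)$. Before twisting, the three bundles are globally generated on the fibers of $\pi$, so the twisted bundles have no higher direct images. By deformation theory, the direct image of the first arrow is the inclusion $T_L\to T_{\P^{N-1}}|_L$. It follows that $\pi_![\mu^*\cN(-L_0)]=[M]$ in $K_0(L)$.

By the projective bundle formula, there exist $\alpha,\beta\in K_0(L)$ such that
$$[\mu^*\cN]=\pi^*\alpha+\pi^*\beta\cdot(1-[\cO_C(-1)])=\pi^*\alpha+\pi^*\beta\cdot[\cO_{L_\infty}].$$
Both $\mu^*\cN$ and $\cO_C(1)$ are trivial on $L_0$, hence $\alpha=c$. Now multiply by $[\cO_C(-L_0)]$ and apply $\pi_!$. As $\pi_![\cO_C(-L_0)]=0$ and $L_0\cap L_\infty=\varnothing$, we find $\beta=[M]$. It remains to take Chern characters.
\end{proof}

\subsection{The normal bundle of the variety of lines}
\label{parQ}

\begin{prop}
\label{chQ}
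One has $c_k(Q)\in\Q\lambda^k$ for all $k\geq0$.
\end{prop}

\begin{proof}
Applying $\pi_*$ to Lemma \ref{chN} and using (\ref{hlambda}), we obtain
$$\pi_*\mu^*\ch(\cN)=\frac{1-e^{-\lambda}}{\lambda}\cdot\ch(M).$$
By (A) and (\ref{ranges}), one has $\ch_k(\cN)\in\Q h^k$ for $k\leq s$. The component of the left-hand side in $H^{2k}(L,\Q)$ is thus a multiple of $\lambda^k$ for $k\leq s-1$. The power series $(1-e^{-\lambda})/\lambda$ is invertible, so the same is true of $\ch_k(M)$, hence of $\ch_k(Q)$ by (\ref{MQ}). Newton's identities now give the result for $k\leq s-1$.

As $L$ has codimension $s$ in $\P^{n-1}$, the self-intersection formula \cite[Corollary 6.3]{Fulton} shows that $c_s(Q)=\deg(L)\,\lambda^s$. Finally, $c_k(Q)=0$ for $k>s$.
\end{proof}

\subsection{Integrality of the Chern roots}
\label{parroots}

\begin{prop}
\label{rootsC}
There exist positive integers $a_1,\dots,a_c$ with sum $c+s$ such that $\mu^*c(\cN)=\prod_{i=1}^c(1+a_ih)$ in $H^*(C,\Q)$.
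\end{prop}

\begin{proof}
By Proposition \ref{chQ}, one can write $c(Q)=\prod_{j=1}^s(1+q_j\lambda)$ with $q_j\in\C$. Then $\ch(Q)=\sum_je^{q_j\lambda}$. Lemma \ref{chN}, (\ref{MQ}) and (\ref{hlambda}) yield
$$\mu^*\ch(\cN)=c+(1-e^{-h})\Big(c\,e^h+\sum_{j=1}^se^{q_jh}\Big)=c\,e^h+\sum_{j=1}^s\big(e^{q_jh}-e^{(q_j-1)h}\big).$$
Equivalently, one has $\mu^*c(\cN)=F(h)$, where
$$F(t):=(1+t)^c\prod_{j=1}^s\frac{1+q_jt}{1+(q_j-1)t}\in\C[[t]].$$
Write the truncation of $F$ in degrees $\leq c$ as $\prod_{i=1}^c(1+a_it)$, with $a_i\in\C$. As $\cN$ has rank $c$, we have $\mu^*c(\cN)=\prod_i(1+a_ih)$, and $\sum_ia_i=c+s$ by (\ref{c1}). Moreover, since $h^k\neq0$ on $C$ for $k\leq r-1$, the coefficients of $F$ in degrees $c+1,\dots,r-1$ vanish. Consequently,
\begin{equation}
\label{Pade}
\prod_{i=1}^c(1+a_it)\prod_{j=1}^s(1+(q_j-1)t)\equiv(1+t)^c\prod_{j=1}^s(1+q_jt)\pmod{t^r}.
\end{equation}
Both sides have degree $\leq c+s$, so they are equal by (\ref{ranges}). The two $(c+s)$-tuples
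\begin{equation}
\label{tuples}
(a_1,\dots,a_c,q_1-1,\dots,q_s-1)\qquad\textrm{and}\qquad(1,\dots,1,q_1,\dots,q_s)
\end{equation}
therefore agree up to order.

Reduce them modulo $\Z$. The classes of the $q_j$ occur in both, and removing them shows that all the $a_i$ are integers. Next, choose $q$ of minimal real part among the~$q_j$. Then $q-1$ occurs in the second tuple and is none of the $q_j$, so that $q=2$. All the entries of (\ref{tuples}) thus have real part $\geq1$, and the $a_i$ are positive.
\end{proof}

To transfer this identity from $C$ to $X$, we need to know that all the Chern classes of $\cN$ lie in the range covered by Barth's theorem.

\begin{prop}
\label{rootsX}
Assume that $\Tan(X)=\P^N$. Then $c\leq s$, and the integers of Proposition \ref{rootsC} satisfy $c(\cN)=\prod_{i=1}^c(1+a_ih)$ in $H^*(X,\Q)$.
\end{prop}

\begin{proof}
A non-zero vector $v\in\C^{N+1}$ defines a section of $\cN(-1)$, which vanishes at the points whose embedded tangent space contains $[v]$. By hypothesis, this zero locus is not empty. For $v$ general, it has pure codimension $c$, because such sections generate $\cN(-1)$. Hence $\int_Xc_c(\cN(-1))\,h^{n-c}>0$.

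The class $\mu_*[C]\in H^{2s}(X,\Q)$ has positive degree, so it is a positive multiple of $h^s$ by (A) and (\ref{ranges}). By the projection formula,
$$0<\int_C\mu^*c_c(\cN(-1))\,h^{r-1-c}=\prod_{i=1}^c(a_i-1)\cdot\int_Ch^{r-1}.$$
We deduce that $a_i\geq2$ for all $i$. As $\sum_i(a_i-1)=s$, this gives $c\leq s$. Using (A) again, we see that $c_k(\cN)\in\Q h^k$ for all $k\leq c$. The coefficients may be read off on~$C$, where these powers of $h$ are non-zero.
\end{proof}

\begin{rem}
Each of the inequalities (\ref{ranges}) fails by one for $X=\Gr(2,5)$. In this case, $L$ is the Segre threefold $\P^1\times\P^2\subset\P^5$, and $c_1(Q)$ is not a multiple of $\lambda$.
\end{rem}

\section{From Chern classes to equations}

We now show that, in a suitable range, a variety with the Chern classes of a complete intersection is a complete intersection (Theorem \ref{numerical}). The lines that are needed for this are constructed in \S\ref{parcontact}. In \S\ref{parindex}, we combine this criterion with the results of Section \ref{seclines}.

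\subsection{Lines with high contact}
\label{parcontact}

Let $X\subset Y\subset\P^N$ be varieties, with $X$ smooth and $Y$ smooth along $X$. Let $\cI\subset\cO_Y$ be the ideal of $X$, and let $E:=(\cI/\cI^2)^\vee$ be the normal bundle of $X$ in $Y$, whose rank $m$ we assume positive. Fix $p\in Y\setminus X$. For $x\in X$, let $\ell_x$ be the line joining $x$ to $p$. If $\ell_x\subset Y$, we say that $\ell_x$ has \emph{contact}~$\geq k$ if all the elements of $\cI_x$ vanish to order $\geq k$ at $x$ when restricted to $\ell_x$.

The next lemma is a tangential form of Ran's argument \cite{Ran}.

\begin{lem}
\label{contact}
Fix $\delta\geq1$. Assume that $c_m(E(-k))\in\Q^*h^m$ for $1\leq k<\delta$. Let $Z_1\subset X$ be a subvariety of dimension $\geq m(\delta-1)$ such that $\ell_x\subset Y$ for all $x\in Z_1$. Then $\ell_x$ has contact $\geq\delta$ for some $x\in Z_1$.
\end{lem}

\begin{proof}
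We construct subvarieties $Z_1\supset Z_2\supset\dots\supset Z_\delta$ with $\dim Z_k\geq m(\delta-k)$, such that $\ell_x$ has contact $\geq k$ for all $x\in Z_k$. The variety $Z_1$ has these properties. Assume that $Z_k$ has been constructed and that $k<\delta$.

Choose a lift $\tilde p\in\C^{N+1}$ of $p$. Let $T$ be the total space of $\cO_{Z_k}(1)$. Its points are the pairs $(x,u)$, where $x=[\tilde x]\in Z_k$ and $u$ is a linear form on $\C\tilde x$. As $p\notin X$, the formula $\varphi(x,u):=[\tilde x+u(\tilde x)\tilde p]$ defines a morphism $T\to\P^N$, which maps the fiber above $x$ isomorphically onto $\ell_x\setminus\{p\}$. It factors through $Y$ because $T$ is reduced.

Let $\cJ\subset\cO_T$ be the ideal of the zero section. If $g$ is a local section of $\cI$, the Taylor coefficients of order $<k$ of $g\circ\varphi$ along the zero section vanish at all points of the reduced scheme $Z_k$, hence vanish. We thus get a morphism $\varphi^*\cI\to\cJ^k$. Its restriction to the zero section is a morphism
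$$E^\vee|_{Z_k}\to\cJ^k/\cJ^{k+1}=\cO_{Z_k}(-k),$$
that is, a section of $E(-k)|_{Z_k}$. This section vanishes at $x$ exactly when $\ell_x$ has contact $\geq k+1$. Since $\dim Z_k\geq m$, the class $c_m(E(-k))$ is non-zero on $Z_k$, so the zero locus is not empty. Any of its irreducible components has codimension $\leq m$ in $Z_k$, and may be taken for $Z_{k+1}$.
\end{proof}

\subsection{A numerical criterion}
\label{parnumerical}

Let $X\subset\P^N$ be smooth. We say that forms $f_1,\dots,f_j\in I_X$ are \emph{transverse} if their differentials are linearly independent at every point of $X$.

\begin{lem}
\label{integral}
Assume that $n\geq c$, and let $f_1,\dots,f_j\in I_X$ be transverse forms. Then they form a regular sequence and generate the homogeneous ideal of a variety $Y$ of codimension $j$, which is smooth along $X$.
\end{lem}

\begin{proof}
Let $Y$ be the scheme defined by the $f_i$. It is smooth of codimension $j\leq c$ along $X$, so only one of its irreducible components meets $X$. On the other hand, all the components of $Y$ have dimension $\geq N-j\geq n\geq c$, hence meet $X$. Thus $Y$ is irreducible of codimension $j$, and the $f_i$ form a regular sequence. The ideal they generate is unmixed. It is prime because $Y$ is irreducible and generically reduced.
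\end{proof}

\begin{thm}
\label{numerical}
Let $X\subset\P^N$ be a smooth variety. Assume that there exist integers $1\leq a_1\leq\dots\leq a_c$ such that $\sum_ia_i\leq n$ and $c(\cN)=\prod_{i=1}^c(1+a_ih)$ in $H^*(X,\Q)$. Then $X$ is a complete intersection of multidegree $(a_1,\dots,a_c)$.
\end{thm}

\begin{proof}
Note that $n\geq c$. We argue in three steps.

\begin{Step}
\label{StepHilbert}
Counting equations.
\end{Step}

Let $X'\subset\P^N$ be a smooth complete intersection of multidegree $(a_1,\dots,a_c)$. The self-intersection formula $c_c(\cN)=d\,h^c$ shows that $d=\prod_ia_i=\deg(X')$. The Todd classes of $X$ and $X'$ are given by the same power series in $h$. By the Riemann--Roch theorem, $X$ and $X'$ have the same Hilbert polynomial. Both are Fano varieties, as their first Chern class is $(N+1-\sum_ia_i)h$. Kodaira vanishing then gives $h^0(X,\cO_X(k))=h^0(X',\cO_{X'}(k))$ for all $k\geq0$. Since $X'$ is projectively normal, we deduce that
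\begin{equation}
\label{count}
\dim(I_X)_k\geq\dim(I_{X'})_k\qquad\textrm{for all }k\geq0.
\end{equation}

\begin{Step}
Choosing a new equation.
\end{Step}

We construct transverse forms $f_1,\dots,f_c\in I_X$ of degrees $a_1,\dots,a_c$ by induction. By Lemma \ref{integral}, they will generate $I_X$. Assume that $f_1,\dots,f_j$ have been constructed for some $0\leq j<c$, and let $Y$ be the variety they define. Set $m:=c-j$ and $\delta:=a_{j+1}$. The normal bundle $E$ of $X$ in $Y$ is the kernel of a surjection $\cN\to\bigoplus_{i\leq j}\cO_X(a_i)$. Hence $c(E)=\prod_{i>j}(1+a_ih)$, and
\begin{equation}
\label{top}
c_m(E(-k))=\prod_{i>j}(a_i-k)\cdot h^m\in\Q^*h^m\qquad\textrm{for }1\leq k<\delta.
\end{equation}

The ideal $I_Y$ has the same Hilbert function as the ideal generated by the first $j$ equations of $X'$. It follows that $\dim(I_Y)_\delta<\dim(I_{X'})_\delta$. By (\ref{count}), there exist a form $f\in(I_X)_\delta$ and a point $p\in Y$ such that $f(p)\neq0$. In particular, $p\notin X$.

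\begin{Step}
The forms $f_1,\dots,f_j,f$ are transverse.
\end{Step}

We must show that the section of $E^\vee(\delta)$ induced by $f$ has no zeros. Suppose that it has some, and let $Z$ be an irreducible component of its zero locus. Then
$$\dim Z\geq n-m\geq n-c\geq\sum_{i=1}^c(a_i-1).$$

Fix a lift $\tilde p$ of $p$. For $i\leq j$, expand $f_i(\tilde x+t\tilde p)=\sum_{k=0}^{a_i}f_{i,k}(\tilde x)\,t^k$, where $f_{i,k}$ is a form of degree $a_i-k$. The form $f_{i,0}=f_i$ vanishes on $X$, and $f_{i,a_i}=f_i(\tilde p)=0$. For $x\in X$, the condition that $\ell_x\subset Y$ is therefore expressed by the vanishing at $x$ of $\sum_{i\leq j}(a_i-1)$ forms of positive degree. It is thus satisfied on a subvariety $Z_1\subset Z$ with
$$\dim Z_1\geq\sum_{i>j}(a_i-1)\geq m(\delta-1).$$

In view of (\ref{top}), Lemma \ref{contact} provides a point $x\in Z_1$ such that $\ell_x$ has contact~$\geq\delta$. The fiber of $E^\vee$ at $x$ is $\cI_x/\km_x\cI_x$, where $\km_x$ is the maximal ideal of $\cO_{Y,x}$. As $x\in Z$, the germ of $f|_Y$ at $x$, read in a trivialization of $\cO(\delta)$, belongs to $\km_x\cI_x$. The degree~$\delta$ form $f|_{\ell_x}$ then vanishes to order $\geq\delta+1$ at $x$, so it is zero. This contradicts $f(p)\neq0$. We may therefore take $f_{j+1}:=f$.
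\end{proof}

\subsection{Fano varieties of large index}
\label{parindex}

\begin{thm}
\label{index}
Let $X\subset\P^N$ be a smooth variety such that $\omega_X\simeq\cO_X(-r)$. If $2r>N+1$, then $X$ is a complete intersection.
\end{thm}

\begin{proof}
We use induction on $N$. By (C), we may assume that $c\geq1$ and $s\geq1$, as $X$ is linear otherwise. Then $n\geq c+2s>c$, so that $N<2n$. If $X$ lies in a hyperplane, the induction hypothesis applies. We thus assume that $X$ is nondegenerate.

Suppose that $\Tan(X)\neq\P^N$. By (B), one has $\Sec(X)\neq\P^N$. Projection from a point outside of $\Sec(X)$ embeds $X$ in $\P^{N-1}$, with the same hyperplane bundle. The image is a complete intersection by induction, hence is linearly normal. This gives $h^0(X,\cO_X(1))\leq N$, which is impossible since $X$ is nondegenerate.

Hence $\Tan(X)=\P^N$. By Proposition \ref{rootsX}, one has $c(\cN)=\prod_i(1+a_ih)$ for positive integers $a_i$ with sum $c+s\leq n$. We conclude by Theorem \ref{numerical}.
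\end{proof}

\section{Varieties of small degree}

To apply Theorem \ref{index}, one needs an upper bound for $s$. In \S\ref{parCastelnuovo}, we obtain one in terms of the degree by Castelnuovo's method. We prove the Barth--Ionescu conjecture in \S\ref{parBI}, and give further applications in \S\ref{parfurther}.

\subsection{A bound on the degree}
\label{parCastelnuovo}

The following lemma is classical.

\begin{lem}
\label{Castelnuovo}
Let $X\subset\P^N$ be a smooth nondegenerate variety with $c\geq1$ and $\omega_X\simeq\cO_X(-r)$. Then $d\geq(s-1)c+2$.
\end{lem}

\begin{proof}
One has $s\geq1$ by (C). A general linear section $\Gamma\subset\P^{c+1}$ of $X$ is a smooth connected nondegenerate curve, and $\omega_\Gamma\simeq\cO_\Gamma(s-2)$ by adjunction. A general hyperplane section $\Sigma\subset\P^c$ of $\Gamma$ consists of $d$ points in linearly general position \cite[III, \S1]{ACGH}. In the exact sequence
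$$H^0(\cO_\Gamma(s-1))\to H^0(\cO_\Sigma(s-1))\to H^1(\cO_\Gamma(s-2))\to H^1(\cO_\Gamma(s-1)),$$
the last two groups have dimensions $1$ and $0$. Hence $\Sigma$ does not impose independent conditions on forms of degree $s-1$. But any set of at most $(s-1)c+1$ points of $\P^c$ in linearly general position does: each of its points is avoided by a union of $s-1$ hyperplanes containing the others.
\end{proof}

\begin{thm}
\label{degree}
A smooth nondegenerate variety $X\subset\P^N$ such that
$$d\leq c\Big\lfloor\frac{n-c}{2}\Big\rfloor+1$$
is a complete intersection.
\end{thm}

\begin{proof}
We may assume that $c\geq1$. As $X$ is nondegenerate, one has $d\geq c+1$, so the hypothesis implies that $n\geq c+2$. By (A), there exists $r\in\Z$ with $\omega_X\simeq\cO_X(-r)$. Lemma \ref{Castelnuovo} shows that $s-1<\lfloor(n-c)/2\rfloor$, hence that $n\geq c+2s$. Theorem \ref{index} applies.
\end{proof}

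\subsection{The Barth--Ionescu conjecture}
\label{parBI}

We will need a part of Fujita's classification of del Pezzo varieties \cite[(8.11)]{Fujita}. Let $X\subset\P^N$ be smooth with $n\geq5$, $d\geq5$ and $\omega_X\simeq\cO_X(1-n)$. Then $d=5$, and $(X,\cO_X(1))$ is isomorphic to $\Gr(2,5)$ or to one of its hyperplane sections, with the Pl\"ucker polarization.

\begin{thm}
\label{BI}
Let $X\subset\P^N$ be a smooth variety with $d\leq n-1$. Then either $X$ is a complete intersection, or $X$ is the Grassmannian $\Gr(2,5)$ in its Pl\"ucker embedding in a linear subspace $\P^9\subset\P^N$.
\end{thm}

\begin{proof}
Replace $\P^N$ with the span of $X$, and assume that $X$ is not a complete intersection. Then $2\leq c\leq d-1\leq n-2$. By (A), one has $\omega_X\simeq\cO_X(-r)$ for some $r\in\Z$, and $s\geq2$ by (C). Theorem \ref{index}, the hypothesis and Lemma \ref{Castelnuovo} give, in this order, the three inequalities
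\begin{equation}
\label{chain}
c+2s\geq n+1\geq d+2\geq(s-1)c+4.
\end{equation}
The last term minus the first one is $(s-2)(c-2)\geq0$. Hence equality holds throughout (\ref{chain}), and either $c=2$ or $s=2$.

Assume that $c=2$. Then $d=2s$ and $n=2s+1$. By (\ref{c1}) and the self-intersection formula,
$$c(\cN)=1+(s+2)h+2s\,h^2=(1+2h)(1+sh).$$
As $s+2\leq n$, Theorem \ref{numerical} shows that $X$ is a complete intersection, contrary to our assumption.

We thus have $s=2$ and $c\geq3$, so that $d=c+2\geq5$ and $n=d+1\geq6$. By Fujita's classification, $(X,\cO_X(1))$ is $\Gr(2,5)$ with its Pl\"ucker polarization. As $N=9$, the embedding is given by the complete linear system.
\end{proof}

\subsection{Further applications}
\label{parfurther}

Recall that $X\subset\P^N$ is said to be $m$-regular if its ideal sheaf satisfies $H^i(\P^N,\cI_X(k))=0$ for all $i\geq1$ and $k\geq m-i$.

\begin{cor}
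\label{regularity}
Let $m\geq2$. A smooth $m$-regular variety $X\subset\P^N$ such that $n\geq c+2m-2$ is a complete intersection.
\end{cor}

\begin{proof}
We may assume that $c\geq2$. By (A), one has $\omega_X\simeq\cO_X(-r)$ for some $r\in\Z$. The group $H^{n+1}(\P^N,\cI_X(-r))\simeq H^n(X,\omega_X)$ is non-zero, so $-r<m-n-1$. This means that $s\leq m-1$, and Theorem \ref{index} applies.
\end{proof}

\begin{rem}
The bound is optimal for $m=2$, $3$ and $4$. Indeed, the varieties $\P^1\times\P^{n-1}$, $\Gr(2,5)$ and $S_{10}$ have these regularities and satisfy $n=c+2m-3$.
\end{rem}

Erman, Sam and Snowden \cite{ESS} have shown that a variety is a complete intersection if the codimension of its singular locus is large enough in terms of $c$ and $d$. Over~$\C$, Theorem \ref{BI} gives a linear bound. We adopt the convention that $\dim\varnothing=-1$.

\begin{cor}
\label{singular}
A variety $X\subset\P^N$ such that $\dim\Sing(X)\leq n-d-3$ is a complete intersection.
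\end{cor}

\begin{proof}
One has $n\geq d+2$, and we use induction on $n$. If $n=d+2$, then $X$ is smooth, and it is not $\Gr(2,5)$, for which $n=d+1$. Theorem \ref{BI} applies.

If $n>d+2$, let $H$ be a general hyperplane. By Bertini's theorem and the induction hypothesis, $X\cap H$ is a complete intersection in $H$, of positive dimension. Hence $H^1(H,\cI_{X\cap H/H}(k))=0$, and the map $H^1(\P^N,\cI_X(k-1))\to H^1(\P^N,\cI_X(k))$ is surjective, for all $k$. As $X$ is integral, the groups $H^1(\P^N,\cI_X(k))$ vanish for $k\leq0$, hence for all $k$. The $c$ equations of $X\cap H$ thus lift to elements of $I_X$. These generate $I_X$ by the graded Nakayama lemma.
\end{proof}

\begin{rem}
The singular locus of a cone over $\Gr(2,5)$ has codimension $d+2$. For every $d\geq3$, that of a cone over $\P^1\times\P^{d-1}$ has codimension $d+1$. Corollary \ref{singular} is therefore optimal for $d=5$, and within one of being optimal for all $d\geq3$.
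\end{rem}

\end{document}
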